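\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fs}{{\mathcal F}}
\newcommand{\Os}{{\mathcal O}}

\begin{document}

\title{Strong accessibility without chain conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Swarup's strong accessibility conjecture for all finitely presented groups that are virtually without $2$--torsion, and in particular for all torsion--free ones. We also show that no one--ended finitely presented group is an HNN extension of itself over $\Z$. This answers a question of Sageev.

Both results come from a structure theorem for hierarchies over slender groups. For finitely presented groups it removes the ascending chain condition from the strong accessibility theorem of Louder and Touikan.
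\end{abstract}

\maketitle

\section*{Introduction}

This paper is about whether a finitely presented group can be split indefinitely. Decompose the group maximally over finite subgroups, decompose the one--ended vertex groups maximally over two--ended subgroups, and repeat. The new splittings need not respect the old edge groups, so Dunwoody's accessibility theorem \cite{dunwoody} gives no bound on the number of rounds. Swarup conjectured that the process stops. In the same direction, Sageev asked whether a one--ended finitely presented group $G$ can satisfy $G \cong G\,\ast_{\Z}$, as the free group of rank two does. Both problems are in Bestvina's list \cite{bestvina}. We answer Sageev's question in the negative, with no further hypothesis (Theorem \ref{sageev}). We prove Swarup's conjecture for every finitely presented group having a finite index subgroup without elements of order two (Theorem \ref{swarup}). This covers all finitely presented groups that are torsion--free, or linear in characteristic zero. We do not settle the conjecture for groups with arbitrary $2$--torsion.

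The underlying result is Theorem \ref{structure}. It says that far enough down any branch of a hierarchy, each group has a single decomposition whose vertex groups are either slender or never split again. It applies when the edge groups are finite or finite--by--$\Z$, and also when they are slender and no slender subgroup maps onto the infinite dihedral group $D_\infty$. Under the second hypothesis it implies that the slender JSJ hierarchy is finite (Theorem \ref{jsj}).

The first general attack on these problems was by Delzant and Potyagailo \cite{dp}, and Vavrichek \cite{vavrichek} used their work to treat hyperbolic groups without $2$--torsion. Louder and Touikan \cite{lt} found an error in \cite{dp} and gave a different argument, of which there is an account in \cite{hill}. Their theorem is the closest to ours. It excludes dihedral actions, as ours does, but it also assumes that certain ascending chains of subgroups of edge groups stabilize. They verify this for hyperbolic and relatively hyperbolic groups and for subgroups of $\mathrm{SL}_n(\Z)$. It cannot be taken for granted in a group containing $\Z[1/2]$, such as a Baumslag--Solitar group, or in one containing an infinite locally finite group. We need no assumption of this kind.

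We keep several ideas from these papers. From \cite{dunwoody,dp} we take the method of passing a $2$--complex down the hierarchy while counting its triangles, with some vertices sent to ends of trees. From \cite{lt} we take the idea of recording which triangles remain adjacent forever. The additional ingredient has an analogue in Forester's work on uniqueness of JSJ decompositions \cite{forester}. There a decomposition is changed, without changing its elliptic subgroups, by expanding a vertex and then collapsing a different edge. This reaches decompositions that slide moves cannot. We do the same one dimension higher. We fix the route that each triangle takes through the hierarchy, expand a vertex of the complex, and collapse the result in a different way (Proposition \ref{nohyperbolic}). The effect is similar to pruning in the Rips machine \cite{bf}. With this move available it is enough to count orbits of cells, and the growth of their stabilizers becomes irrelevant. The commensurator argument of \cite{forester} is also used, in the answer to Sageev's question.

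Section \ref{prelimsec} introduces the complexes and two basic moves between them. Section \ref{minimalsec}, which contains most of the work, studies complexes of least complexity and proves the structure theorem. The applications are in Section \ref{finitesec}.

\section{Preliminaries} \label{prelimsec}

Groups act on trees without inversions. The reverse of an oriented edge $e$ is written $\overline{e}$. If $x$ and $y$ are vertices or ends of a tree then $[x,y]$ is the geodesic between them, which is empty when $x$ and $y$ are the same end. We call a group \emph{slender} when all of its subgroups are finitely generated. A slender group acting on a tree either fixes a vertex, or contains a hyperbolic element and preserves its axis \cite{ds}.

\begin{definition} \label{chain}
A \emph{chain} for $G$ is a sequence $G = G_0 \supseteq G_1 \supseteq \cdots$ together with $G_i$--trees $T_i$ and vertices $p_i \in T_i$, such that $G_{i+1}$ is the stabilizer of $p_i$. It is \emph{admissible} if one of the following holds:
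\begin{enumerate}
\item \label{cyc} every edge stabilizer of every $T_i$ is finite, or maps onto $\Z$ with finite kernel;
\item \label{sl} every edge stabilizer of every $T_i$ is slender, and no slender subgroup of $G$ maps onto $D_\infty$.
\end{enumerate}
The word \emph{elementary} means virtually cyclic (possibly finite) in case (\ref{cyc}), and slender in case (\ref{sl}).
\end{definition}

In both cases, subgroups of edge stabilizers are slender and do not map onto $D_\infty$. Such a group, acting on a tree, fixes a vertex or acts on a line by translations. Until the end of Section \ref{minimalsec} we fix a finitely presented group $G$ and an admissible chain.

\begin{definition}
A \emph{node of level $i$} is a coset $\nu = gG_i$. Its stabilizer $G_\nu$ acts on the tree $T_\nu$, the fiber over $\nu$ of $G \times_{G_i} T_i \to G/G_i$. The \emph{children} of $\nu$ are the nodes of level $i+1$ that it contains. We identify the child $gG_{i+1}$ with the vertex $[g,p_i]$ of $T_\nu$. An \emph{address} is a sequence of nodes $\nu_0, \nu_1, \ldots$, starting at level $0$, in which each term is a child of the one before. The group $G$ acts on the set of addresses.
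\end{definition}

A subgroup that fixes an address remains elliptic at every level. Such subgroups are called $\mathcal{H}$--elliptic in \cite{lt}.

\begin{definition} \label{labels}
We define, $G$--equivariantly and by induction on the level, a set $\Omega_\nu$ of \emph{labels} at each node $\nu$, and a \emph{position} $f(\omega)$ for each $\omega \in \Omega_\nu$. The stabilizer of a label will be trivial or conjugate to an edge stabilizer of some $T_i$. At level $0$ the set of labels is $G$.

If the stabilizer of $\omega \in \Omega_\nu$ fixes a vertex of $T_\nu$, let $f(\omega)$ be such a vertex. Otherwise it translates along a line, and $f(\omega)$ is one of the two ends of this line. In case (\ref{sl}) we choose the end so that it depends only on the line. This is possible because the full stabilizer of the line is slender, and hence fixes both ends.

For a vertex $p$ of $T_\nu$, let $\Omega_p$ be the disjoint union of $f^{-1}(p)$ and the set of oriented edges starting at $p$. Define $\pi_p \colon \Omega_\nu \to \Omega_p$ by letting $\pi_p(\omega)$ be $\omega$ if $f(\omega) = p$, and the first edge of $[p,f(\omega)]$ otherwise. When $p$ is a child of $\nu$ this defines the labels at $p$.
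\end{definition}

For distinct labels $\omega, \omega' \in \Omega_\nu$ we have
\begin{equation} \label{distinct}
\pi_p(\omega) \neq \pi_p(\omega') \iff p \in [f(\omega), f(\omega')].
\end{equation}
Hence three distinct labels have distinct images at no more than one vertex, the median of their positions. We call this vertex their \emph{center}. It exists unless two of the positions are the same end. By composing the maps $\pi_p$, a label at $\nu$ has an image at every later node of any address through $\nu$.

\begin{lemma} \label{fixes}
Suppose that $k \in G$ fixes two of three labels at $\nu$ that have a center. In case \textup{(\ref{cyc})} assume also that $k$ has finite order. Then $k$ fixes the center.
\end{lemma}

\begin{proof}
The element $k$ is elliptic in $T_\nu$. This is clear in case (\ref{cyc}). In case (\ref{sl}), if $k$ were hyperbolic then the stabilizers of both labels would translate along its axis, and the two positions would be the same end. An elliptic element fixing both positions fixes the geodesic between them pointwise.
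\end{proof}

\begin{definition}
A \emph{model} $X$ of level $i$ is a family of simply connected spaces $X_\nu$, one for each node of level $i$, built from the following pieces.
\begin{itemize}
\item \emph{Vertices}, each having a label in $\Omega_\nu$.
\item \emph{Edges}, each joining two vertices with different labels. Multiple edges are allowed.
\item \emph{Triangles}, which are $2$--cells attached along closed edge paths of length three.
\item \emph{Ties}. A tie is an arc joining the midpoints of two edges that have the same pair of labels. It is assigned an address through $\nu$ along which the images of these two labels stay distinct.
\end{itemize}
We require that $G$ act on $X = \bigsqcup X_\nu$, compatibly with its actions on nodes, labels and addresses, and with finitely many orbits of triangles. Edges of $X$ may be inverted. The number of orbits of triangles is denoted $n(X)$.
\end{definition}

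The $2$--skeleton of a large enough Rips complex of $G$ is a model of level $0$. Ties are needed only to keep the complex connected in one case of Proposition \ref{nohyperbolic}, and they are never counted. The \emph{center} of a triangle is the center of its labels, if there is one.

\begin{definition} \label{descent}
The \emph{descent} of a model $X$ is the following family of spaces at the next level. Let $p$ be a child of $\nu$. Call an edge of $X_\nu$ \emph{short at $p$} if its two labels have the same image under $\pi_p$, and \emph{long at $p$} otherwise.

First consider a tie whose address passes through a child $q \neq p$. By (\ref{distinct}), at least one of its two labels is sent by $\pi_p$ to the edge pointing from $p$ to $q$. Slide both ends of the tie to the vertices with this label, and regard it as a short edge. The ties whose addresses pass through $p$ are kept.

Now collapse each short edge to a point, and likewise each triangle with three short sides. Collapse each triangle with exactly one short side to an edge, identifying its two long sides. Relabel the vertices using $\pi_p$, and call the result $X_p$. If there was a choice in sliding a tie then both of its edges were short, so $X_p$ does not depend on the choice.
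\end{definition}

Note that triangles are never identified with each other. The triangles of $X_p$ are exactly those of $X_\nu$ with center $p$.

\begin{definition}
Choose a $G$--invariant set of pairs of oriented edges of a model, such that the two edges of each pair have the same initial vertex and the same terminal label. A \emph{fold} identifies the two edges of every pair, including their terminal vertices. No triangles or ties are identified.
\end{definition}

\begin{lemma}
Descents and folds of models are models.
\end{lemma}

\begin{proof}
Only simple connectivity needs comment. Sliding ties does not change the homotopy type. After that, each move is a quotient map in which any two points with the same image are joined by a path whose image is a null-homotopic loop. Hence every loop in the quotient lifts up to homotopy.
\end{proof}

\section{Models of least complexity} \label{minimalsec}

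Call a model \emph{tight} if $n(X)$ is least among all models of all levels. In a tight model every triangle has a center, and this center is a child, since otherwise the descent would have fewer orbits of triangles. Thus the descent is tight and has the same triangles. Repeating this, each triangle determines an address.

\begin{definition}
A \emph{class} in a tight model is a pair $(e,\alpha)$, where $e$ is an oriented edge and $\alpha$ is the address of a triangle containing $e$. The class is \emph{mixed} if $e$ also lies in a triangle with a different address. Let $c(X)$ and $m(X)$ be the numbers of $G$--orbits of classes and of mixed classes. Both are at most $6n(X)$. A tight model is \emph{minimal} if $(c(X),m(X))$ is lexicographically least among tight models of all levels.
\end{definition}

Our goal is to prove that $m(X) = 0$ for minimal models.

\begin{lemma} \label{classes}
Let $X$ be a minimal model.
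\begin{enumerate}
\item \label{c1} Any finite sequence of descents and folds, starting from $X$, induces a bijection on orbits of classes.
\item \label{c2} The descent of $X$ is minimal, and a class is mixed if and only if its image in the descent is mixed.
\item \label{c3} Let $(e,\alpha)$ and $(e',\alpha)$ be classes whose edges have the same initial vertex. If the terminal labels of $e$ and $e'$ have the same image at some node of $\alpha$, then there is $g \in G$ with $ge = e'$ and $g\alpha = \alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each move preserves the triangles and their addresses, so it induces an equivariant surjection on classes. Claim (\ref{c1}) follows because $c(X)$ is least.

If $(e,\alpha)$ is not mixed then all triangles containing $e$ have the same center $p$, and $e$ is identified with no other edge in $X_p$. So the image class is not mixed. Claim (\ref{c2}) follows from this, (\ref{c1}), and the minimality of $m(X)$.

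For (\ref{c3}), descend to the level of the given node. The images of $e$ and $e'$ at that node can be folded together, which identifies the two classes. Now apply (\ref{c1}).
\end{proof}

The \emph{link} of a vertex $v \in X_\nu$ is the graph whose vertices are the oriented edges starting at $v$, with one edge for each triangle containing $v$. Edges of links are called \emph{corners}. A corner has the center and the address of its triangle. By a \emph{link component} we always mean one containing a corner. The stabilizer of a link component has finitely many orbits of corners in it. If $v$ has label $\omega$, we say that a vertex $q'$ of $T_\nu$ is \emph{below} a vertex $q \neq q'$ when $q \in [q', f(\omega)]$.

\begin{lemma} \label{top}
Let $\Gamma$ be a connected subgraph of the link of $v$ in a tight model. Let $q$ be a center of a corner of $\Gamma$ that is not below any other such center. Then every vertex of $\Gamma$ is long at $q$. The image of $\Gamma$ in $X_q$ is a connected subgraph of a link, whose corners are those of $\Gamma$ with center $q$. The two ends of every other corner of $\Gamma$ are identified in $X_q$. If $\Gamma$ is a link component then so is its image.
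\end{lemma}

\begin{proof}
The ends of a corner with center $q$ are long at $q$. Suppose that a corner of $\Gamma$ with center $q'$ joins $e$ to $e'$, with terminal labels $x$ and $x'$, and that $e$ is long at $q$. Then $q$ and $q'$ both lie on $[f(x),f(\omega)]$. By the choice of $q$ we have $q \in [q',f(\omega)] \subseteq [f(x'),f(\omega)]$, so $e'$ is long at $q$. This proves the first statement.

It follows that a corner of $\Gamma$ with center other than $q$ comes from a triangle whose only short side is opposite $v$. Its two ends are therefore identified. If $\Gamma$ is a whole component, then these are the only identifications involving vertices of $\Gamma$, and the last statement follows.
\end{proof}

We will show that in a minimal model the stabilizer of a link component contains no hyperbolic element. Suppose otherwise. From here through Proposition \ref{nohyperbolic}, $X$ is a minimal model, $v \in X_\nu$ is a vertex with label $\omega$, and $L$ is a component of its link whose stabilizer $V$ contains an element that is hyperbolic in $T_\nu$.

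The group $V$ fixes $\omega$, so it acts by translations on a line $\ell$. Order $\ell$ so that $f(\omega) = +\infty$. Let $K$ be the kernel of the action of $V$ on $\ell$. It is finite in case (\ref{cyc}).

\begin{definition}
The \emph{height} $h(e)$ of a vertex $e$ of $L$ is the projection to $\ell \cup \{\pm \infty\}$ of the position of its terminal label. A corner is \emph{horizontal} if its ends have the same height, and \emph{ascending} otherwise. A \emph{terrace} is a component of the graph formed by all vertices of $L$ and the horizontal corners. A \emph{step} is a class $(e,\alpha)$, where $e$ is the lower end of an ascending corner with address $\alpha$.
\end{definition}

Since all triangles have centers, no vertex of $L$ has height $+\infty$ and no horizontal corner has height $-\infty$. The center of a horizontal corner projects to the height of its ends. The center of an ascending corner is the height $p$ of its upper end.

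In particular, if $(e,\alpha)$ is a step then every corner at $e$ with address $\alpha$ is ascending, with lower end $e$ and the same center $p$. We call $h(e)$ the \emph{bottom} of the step and $p$ its \emph{top}. The step \emph{leaves} the terrace containing $e$. It \emph{enters} each terrace containing the upper end of one of these corners, and we say that the corner enters that terrace too.

At the node $p$, two of the labels of an ascending corner with center $p$ are the two edges of $\ell$ at $p$, and $K$ fixes them. Applying Lemma \ref{fixes} at each later level gives:
\begin{equation} \label{kfixes}
\text{$K$ fixes the address of every step.}
\end{equation}

\begin{lemma} \label{entering}
The steps entering a given terrace lie in a single $K$--orbit.
\end{lemma}

\begin{proof}
Let the terrace have height $p$. Two steps entering it are joined by a path $e_0, \ldots, e_r$ in $L$, with corners $t_1, \ldots, t_r$, such that $e_1, \ldots, e_{r-1}$ lie in the terrace and $t_1$, $t_r$ are ascending corners giving the two steps. We use induction on $r$.

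Apply Lemma \ref{top} to this path, then to its image in the descent, and so on. The first center chosen is $p$. Some corner survives at every stage, so the chosen centers lie on the address $\alpha$ of one of the $t_i$. If $t_i$ has a different address, then the terminal labels of $e_{i-1}$ and $e_i$ eventually have the same image along $\alpha$. The terminal labels of $e_0$ and $e_r$ already have the same image at $p$.

Let $t_a$ and $t_b$ be the first and last corners with address $\alpha$. Then the terminal labels of $e_{a-1}$ and $e_b$ eventually have the same image along $\alpha$. By Lemma \ref{classes}(\ref{c3}) there is $g$ with $ge_{a-1} = e_b$ and $g\alpha = \alpha$. This element preserves $L$ and fixes $p$, so $g \in K$ and $h(e_{a-1}) = h(e_b)$.

If $a = 1$ then $h(e_b) < p$, so $b = r$ and $g$ takes the first step to the second. If $a > 1$ then $h(e_b) = p$, so $b < r$. In this case
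\[ ge_0, \ \ldots, \ ge_{a-1} = e_b, \ \ldots, \ e_r \]
is a shorter path of the same kind, joining a $K$--translate of the first step to the second.
\end{proof}

Let $D$ be the directed graph whose vertices are the $K$--orbits of terraces and of steps. There is an arrow from the orbit of a terrace to the orbit of each step leaving it, and from the orbit of a step to the orbit of each terrace it enters, with repeated arrows discarded. Then $V$ acts on $D$ with finitely many orbits of vertices, and $D$ is connected because $L$ is. By Lemma \ref{entering}, at most one arrow ends at each vertex.

Call a step \emph{final} if no step leaves any terrace that it enters.

\begin{lemma} \label{finalexists}
There is a final step.
\end{lemma}

\begin{proof}
The \emph{parent} of a $K$--orbit of steps is obtained by following two arrows of $D$ backwards, when this is possible. Suppose that no step is final. Then every $K$--orbit of steps is a parent. The partially defined parent map on the finite set of $V$--orbits of steps is therefore onto, so it is everywhere defined and bijective.

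Two $K$--orbits with the same parent thus lie in one $V$--orbit. They have the same finite bottom, so they are equal. Hence the parent map permutes the $K$--orbits of steps, and it does so transitively because $D$ is connected. These orbits form a bi-infinite sequence in which the top of each is the bottom of the next.

Let $(e,\alpha)$ be a step with top $p$, and consider any corner of $L$ having an end of height less than $p$. By the last paragraph there are two possibilities. Either the other end also has height less than $p$, and the two ends are identified in $X_p$. Or the corner belongs to a $K$--translate of $(e,\alpha)$, and it has address $\alpha$ by (\ref{kfixes}). So in $X_p$ the edge $e$ is identified only with vertices of $L$ of height less than $p$, and every triangle containing its image has address $\alpha$. That is, the image of $(e,\alpha)$ is not mixed.

On the other hand, some step enters the terrace of $e$. Hence $e$ lies on a horizontal corner or is the upper end of an ascending corner. The center of that corner projects to $h(e) < p$, so $(e,\alpha)$ is mixed in $X$. This contradicts Lemma \ref{classes}(\ref{c2}).
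\end{proof}

\begin{lemma} \label{lower}
If $(e,\alpha)$ is a step with top $p$, then some triangle containing $e$ has its center below $p$. In particular every step is mixed.
\end{lemma}

\begin{proof}
This is clear if $e$ lies on a horizontal corner or is the upper end of an ascending corner. Otherwise $\{e\}$ is a terrace that no step enters, so its $K$--orbit is a source of $D$. A connected directed graph with at most one arrow ending at each vertex has at most one source. Hence $Ve = Ke$, and some hyperbolic element of $V$ fixes $e$. This element or its inverse takes a triangle with center $p$ containing $e$ to the required triangle.
\end{proof}

\begin{proposition} \label{nohyperbolic}
In a minimal model, the stabilizer of a link component of $X_\nu$ contains no element that is hyperbolic in $T_\nu$.
\end{proposition}

\begin{proof}
We keep the assumptions above and construct a model of smaller complexity. Let $s = (e,\alpha)$ be a final step, with top $p$. Let $\Fs$ be the set of $G$--translates of the terraces entered by $s$. Each $\Lambda \in \Fs$ has a height $p(\Lambda)$, which is a node in the orbit of $p$.

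\smallskip
\emph{Inner edges.}
Pass to the descent of $X$. The vertices of $\Lambda \in \Fs$ are long at $p(\Lambda)$. Call their images in $X_{p(\Lambda)}$ the \emph{inner edges} of $\Lambda$; these are oriented edges. Since $s$ is final, every corner meeting $\Lambda$ lies in $\Lambda$ or enters it. This has two consequences. First, a vertex of $\Lambda$ is identified in $X_{p(\Lambda)}$ only with other vertices of $\Lambda$, so each inner edge belongs to just one member of $\Fs$. Second, if a vertex of $\Lambda$ has terminal label $x$, then every triangle containing it has its center on $[p(\Lambda), f(x)]$.

We claim that the image of $e$ in $X_p$ is not inner, and neither is its reverse. Otherwise $e$ or $\overline{e}$ is a vertex of some $\Lambda \in \Fs$ with $p(\Lambda) = p$. In the first case $\Lambda$ is a terrace of $L$ of height $p$, whereas $h(e) < p$. In the second case every triangle containing $e$ has its center on $[p,f(\omega)]$, contrary to Lemma \ref{lower}.

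\smallskip
\emph{Folding.}
For each $\Lambda \in \Fs$, consider the lower ends of the corners entering $\Lambda$. Their images in $X_{p(\Lambda)}$ have a common initial vertex and a common terminal label. Fold them together, for all $\Lambda$, and call the resulting model $Y$. By Lemma \ref{entering} the folded edges are translates of the image of $e$. By the claim, no inner edge is identified with another edge.

Let $\Os$ be the orbit of the image of $s$ among the classes of $Y$. By Lemma \ref{entering} and (\ref{kfixes}), all steps entering $\Lambda$ have the same address, so they map to a single class $\sigma(\Lambda) \in \Os$. By Lemma \ref{classes}(\ref{c1}), the only classes of $X$ that map into $\Os$ are the translates of $s$. Each end of a corner determines a class, and we conclude that every corner of $Y$ is of one of three types:
\begin{itemize}
\item[(i)] both ends are inner edges of the same $\Lambda$;
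\item[(ii)] one end is an inner edge of some $\Lambda$, and the other has class $\sigma(\Lambda)$;
\item[(iii)] neither end is inner, and neither has its class in $\Os$.
\end{itemize}

\smallskip
\emph{Expansion.}
For $\sigma = (d,\beta) \in \Os$ put $\overline{\sigma} = (\overline{d},\beta)$. Either all of the classes $\overline{\sigma}$ lie in $\Os$, which we call the symmetric case, or none do. For each $\sigma \in \Os$ add a vertex $v_\sigma$, with the same label as the initial vertex of $d$, and join it to that vertex by an auxiliary arc. Also add an oriented edge $d_\sigma$ starting at $v_\sigma$. In the non-symmetric case $d_\sigma$ ends at the terminal vertex of $d$, and we add a $2$--cell bounded by $d$, $d_\sigma$ and the auxiliary arc. In the symmetric case $d_\sigma$ ends at $v_{\overline{\sigma}}$ and is the reverse of $d_{\overline{\sigma}}$, and we add a square bounded by $d$, $d_\sigma$ and the two auxiliary arcs.

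Now move the initial point of each inner edge of $\Lambda$ to $v_{\sigma(\Lambda)}$. For each $\sigma = (d,\beta) \in \Os$, attach the triangles that contain $d$ and have address $\beta$ along $d_\sigma$ instead of $d$. The boundary of every triangle is still a closed path. Indeed, at a corner of type (i) or (ii) both edges now start at $v_{\sigma(\Lambda)}$, and at a corner of type (iii) both start where they did before. Call the resulting space $Z$.

By the claim, no end of any of the edges $d$ has been moved. Let $W_0 \subseteq Z$ consist of the old vertices and these edges, and let $W$ be the union of $W_0$ with the closed new $2$--cells. Then $W$ deformation retracts to $W_0$, by shrinking the auxiliary arcs and pushing each $d_\sigma$ onto $d$. The space $Y$ is obtained from $Z$ by collapsing $W$ to $W_0$ along this retraction. Hence $Z \to Y$ is a homotopy equivalence.

\smallskip
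\emph{Collapse.}
Each auxiliary arc lies in just one $2$--cell, so we may instead collapse $Z$ by pushing in from these arcs. In the non-symmetric case this removes the auxiliary arcs and the new $2$--cells. In the symmetric case we push in from both sides of each square, leaving an arc from the midpoint of $d$ to the midpoint of $d_\sigma$. We regard this arc as a tie with address $\beta$. In either case the result $Y'$ is a deformation retract of $Z$, and hence a model. It has the same triangles as $X$, with the same addresses.

The classes of $Y'$ correspond bijectively to those of $Y$, so $c(Y') = c(X)$. A class of $X$ that is not mixed stays so in the descent. It stays so in $Y$, because only edges carrying mixed classes were folded, and it clearly stays so in $Y'$. But $s$ is mixed by Lemma \ref{lower}, and its image in $Y'$ is not. Thus $m(Y') < m(X)$, a contradiction.
\end{proof}

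\begin{proposition} \label{unmixed}
A minimal model has no mixed classes.
\end{proposition}

\begin{proof}
All minimal models have the same value of $m$, so it suffices to treat one. Choose a minimal model $X$ with as many orbits of link components as possible. There are at most $3n(X)$ of them.

Let $L$ be a link component at a vertex with label $\omega$. Some center of a corner of $L$ is below no other. If $f(\omega)$ is a vertex, take a center nearest to it. If $f(\omega)$ is an end, then the stabilizer of $L$ preserves a Busemann function for this end, by Proposition \ref{nohyperbolic}. This function takes finitely many values on the centers, and we take a center that is furthest toward the end.

By Lemma \ref{top}, the corners of $L$ with this center form a link component $L'$ of the descent. The center is unique, since that lemma shows that all the others are below it. So $L \mapsto L'$ is an equivariant injection. The descent is minimal, and by the choice of $X$ this injection is onto. Every corner of $L$ survives in the descent, and therefore lies in $L'$. That is, all corners of $L$ have the same center.

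The descent has as many orbits of link components as $X$, so the argument can be repeated. Hence all corners of $L$ have the same address.
\end{proof}

\begin{theorem} \label{structure}
Let $G = G_0 \supseteq G_1 \supseteq \cdots$ be an admissible chain for a finitely presented group. There is an integer $N$ with the following property. For each $j \geq N$ there is a $G_j$--tree $B_j$ with elementary edge stabilizers, in which every vertex stabilizer is elementary or fixes an address through the node $G_j$.
\end{theorem}

\begin{proof}
Let $N$ be the level of some minimal model. By Lemma \ref{classes}(\ref{c2}) there is a minimal model $X$ of each level $j \geq N$. Let $\nu$ be the node $G_j$. Consider the equivalence relation on unoriented edges of $X_\nu$ generated by lying in a common triangle. Call an equivalence class, together with its triangles and vertices, a \emph{plate}. Plates are connected, and distinct plates meet only in vertices. By Proposition \ref{unmixed} all triangles in a plate have the same address.

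Let $B_j$ be the graph with a vertex for each plate, vertex and tie of $X_\nu$. Join each plate to each of its vertices, and join each tie to the plate at each of its two ends. Then $X_\nu$ is homotopy equivalent to a graph of connected spaces over $B_j$. Since $X_\nu$ is simply connected, $B_j$ is a tree, and $G_j$ acts on it without inversions.

The stabilizer of a vertex of $X_\nu$ fixes a label. The stabilizer of a tie, or of a plate consisting of a single edge, preserves a pair of labels. All of these groups are elementary, and hence so are the edge stabilizers of $B_j$. The stabilizer of any other plate fixes the address of its triangles.
\end{proof}

\section{Finiteness of hierarchies} \label{finitesec}

A \emph{hierarchy} for $G$ is obtained by decomposing $G$ as a finite graph of groups, decomposing some of the vertex groups in turn, and so on. We take all of the Bass--Serre trees to be minimal. By K\"onig's lemma an infinite hierarchy has an infinite branch, and a branch is a chain.

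A subgroup of $H$ is \emph{universally elliptic in $H$} if it fixes a vertex in every $H$--tree with elementary edge stabilizers.

\begin{lemma} \label{stops}
In the situation of Theorem \ref{structure}, suppose that $N \leq j < k$ and that $G_k$ is non-elementary and universally elliptic in $G_j$. Then $G_k$ fixes a vertex of $T_k$.
\end{lemma}

\begin{proof}
The group $G_k$ fixes a vertex of $B_j$, and hence fixes an address $(\nu_i)$ with $\nu_j = G_j$. For $j \leq i < k$ it fixes no edge of $T_i$, so $p_i$ is its only fixed vertex there. By induction $\nu_k = G_k$, and $\nu_{k+1}$ is the required vertex.
\end{proof}

The vertex groups of a JSJ decomposition over slender groups are slender, quadratically hanging with slender fiber, or universally elliptic; see \cite{fp} and \cite[Section 6]{gl}. In a \emph{slender JSJ hierarchy} we stop at groups of the first two kinds, and at groups whose JSJ decomposition is trivial. The next result is the finiteness theorem of \cite{lt} for these hierarchies, without the chain condition.

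\begin{theorem} \label{jsj}
Let $G$ be a finitely presented group in which no slender subgroup maps onto $D_\infty$. Consider a hierarchy of non-trivial decompositions over slender groups, in which a vertex group is decomposed further only if it is non-slender and universally elliptic in the group just above it. Then the hierarchy is finite. In particular every slender JSJ hierarchy of $G$ is finite.
\end{theorem}

\begin{proof}
An infinite branch would be an admissible chain, and would contradict Lemma \ref{stops} with $k = j+1$.
\end{proof}

For the rest of the paper, elementary means virtually cyclic. A decomposition over finite (respectively, two--ended) groups is \emph{maximal} if no vertex group splits over a finite (respectively, two--ended) group relative to its incident edge groups. Vertex groups of such decompositions of a finitely presented group are finitely presented. The following lemma is standard; compare \cite[Section 2]{ripssela}.

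\begin{lemma} \label{maximal}
Let $H$ be one--ended and finitely presented, and let $T$ be the tree of a maximal decomposition over two--ended groups. Every finitely generated one--ended subgroup $A$ of a vertex stabilizer $H_v$ is universally elliptic in $H$.
\end{lemma}

\begin{proof}
If not, then $A$ fixes no vertex in some minimal $H$--tree $U$ with one orbit of edges and a two--ended edge stabilizer $C$. If $C$ is not elliptic in $T$, then $H_v$ meets each conjugate of $C$ in a finite group. Then $A$ splits over a finite group, which is impossible.

So $C$ is elliptic in $T$. By \cite[Proposition 2.2]{gl} there is an $H$--tree $\widehat{U}$ with equivariant maps to both $U$ and $T$. We may take it to be minimal, and then its edge stabilizers are infinite because $H$ has one end. Each edge stabilizer of $T$ contains one of these, necessarily with finite index, and so is elliptic in $U$. The group $H_v$ does not split relative to its incident edge groups over a two--ended group, by maximality, or over a finite group, since $H$ has one end. Hence $H_v$ fixes a vertex of $U$, a contradiction.
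\end{proof}

To pass to finite index subgroups we use a theorem of Papasoglu \cite[Theorem 7.1]{papasoglu}. It concerns the JSJ decompositions over two--ended groups \cite{ds} of one--ended finitely presented groups that are not virtually surface groups. It says that a quasi-isometry between two such groups takes each vertex stabilizer to within finite Hausdorff distance of a vertex stabilizer. In these decompositions every vertex group is either hanging, and then virtually free, or universally elliptic. The theorem is not needed when $G$ itself has no $2$--torsion.

\begin{theorem} \label{swarup}
Let $G$ be a finitely presented group having a finite index subgroup with no elements of order two. Decompose $G$ maximally over finite groups, decompose the one--ended vertex groups maximally over two--ended groups, and repeat with the vertex groups obtained. Whatever choices are made, after finitely many rounds all of the groups reached are finite, or are one--ended and do not split over a two--ended group.
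\end{theorem}

\begin{proof}
Otherwise there is a chain with virtually cyclic edge stabilizers such that, for every odd $j$, the group $G_j$ is one--ended and $T_j$ is a non-trivial maximal decomposition over two--ended groups. By Lemma \ref{maximal}, $G_{j+2}$ is universally elliptic in $G_j$ for odd $j$.

Let $H$ be a finite index subgroup without $2$--torsion, and put $H_i = H \cap G_i$. A two--ended group without $2$--torsion maps onto $\Z$ with finite kernel. So the groups $H_i$, acting on the trees $T_i$, form an admissible chain for $H$.

We check that $H_{j+2}$ is universally elliptic in $H_j$ for odd $j$. The group $G_j$ is not virtually a surface group, since it has the one--ended subgroup $G_{j+2}$ of infinite index. This subgroup lies in a vertex stabilizer of the JSJ decomposition of $G_j$. By Papasoglu's theorem it lies in a bounded neighborhood of a vertex stabilizer $P$ of the JSJ decomposition of $H_j$. Hence $P$ contains a finite index subgroup of $H_{j+2}$. In particular $P$ is not virtually free, so it is universally elliptic in $H_j$, and so is $H_{j+2}$.

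By Lemma \ref{stops}, $H_{j+2}$ fixes a vertex of $T_{j+2}$ for large odd $j$. Then $G_{j+2}$ does too, a contradiction.
\end{proof}

We now turn to Sageev's question. Here the splittings are not assumed to be maximal, and torsion is unrestricted.

\begin{theorem} \label{sageev}
There is no infinite sequence of one--ended finitely presented groups $G_0, G_1, \ldots$ in which each $G_i$ is an HNN extension of $G_{i+1}$ over an infinite cyclic group. In particular, no one--ended finitely presented group $G$ satisfies $G \cong G\,\ast_{\Z}$.
\end{theorem}

\begin{proof}
Such a sequence, with its Bass--Serre trees $T_i$, is an admissible chain. Let $N$ and $B = B_N$ be given by Theorem \ref{structure}, and let $k \geq N$. We claim that every subgroup of $G_k$ that is elliptic in $B$ is elliptic in $T_k$.

For a vertex $b$ of $B$ let $A_b$ be its stabilizer in $G_k$. If $A_b$ is not virtually cyclic then it fixes an address through $G_N$. As in Lemma \ref{stops}, this address passes through $G_k$, so $A_b$ is elliptic in $T_k$. In particular $G_k$ fixes no vertex of $B$. Let $B'$ be its minimal subtree. As $G_k$ has one end, the stabilizers in $G_k$ of edges of $B'$ are two--ended.

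Suppose that $b$ and $b'$ are adjacent in $B'$ and that $A_b$ is elliptic in $T_k$. Then so is $A_{b'}$, because it is either not virtually cyclic or contains $A_b \cap A_{b'}$ with finite index. So if the claim fails then no $A_b$ with $b \in B'$ is elliptic in $T_k$. These groups are then all two--ended and commensurable with each other. Hence some element that is hyperbolic in $T_k$ has all of $G_k$ as its commensurator. By \cite[Lemma 2.5]{forester} the commensurator of a hyperbolic element preserves its axis. Thus $T_k$ is a line and $G_{k+1}$ is virtually cyclic, which is false. This proves the claim.

The claim gives a $G_k$--equivariant map from $B'$ onto $T_k$. Every edge stabilizer of $T_k$ therefore contains an edge stabilizer of $B'$, with finite index, and so is elliptic in $B$.

We now show by induction on $k$ that $G_N$ is the fundamental group of a graph of groups with one vertex group $G_k$ and $k-N$ loops, whose edge groups are elliptic in $B$. This is trivial for $k = N$. Given such a decomposition, the claim shows that the incident edge groups are elliptic in $T_k$. So the vertex can be refined using $G_k = G_{k+1}\,\ast_{\Z}$, and the new edge group is elliptic in $B$. It follows that $G_N$ maps onto free groups of arbitrarily large rank. This is impossible, as $G_N$ is finitely generated.
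\end{proof}

\begin{remark}
The main obstacle to Swarup's conjecture for all finitely presented groups is in Definition \ref{labels}. An edge group that acts on a later tree as $D_\infty$ fixes no vertex and no end, so its label has no position. Our argument does not treat hierarchies in which this happens and cannot be avoided by passing to a finite index subgroup.
\end{remark}

\end{document}
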